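# Prime occurrences of words in non-Pisot substitutive sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in a sequence generated by a two-letter substitution with expanding matrix and coprime lengths, every factor of length $n$ occurs at a prime position bounded by a power of $n$. This comes from an asymptotic formula for prime occurrences, valid for words of length up to $N^c$ and in intervals of length $N^{1-c}$.

## 1. Introduction

The aim of this paper is to find where a word occurs at a prime position in a substitutive sequence. F. Durand [Du] characterized primitive substitutive sequences by means of return words. One step of his proof shows that a word of length $n$ comes back after at most $Cn$ letters (see also [DHS]). We ask what remains of this when only prime positions are allowed. For periodic sequences this is the problem of the least prime in an arithmetic progression, solved by Linnik.

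Frequencies along the primes are known for several classes. The Sturmian case goes back to Vinogradov. C. Mauduit and J. Rivat [MR] treated the Thue–Morse sequence, and C. Müllner [Mü] the automatic sequences. M. Drmota, C. Müllner and L. Spiegelhofer [DMS] treated the Zeckendorf sum of digits, and put forward the problem for general morphic sequences. S. Chang and J. Verwee [CV] treated a family of Pisot substitutions. For sets of polynomially small density in base 2, see J. Bourgain [Bo2]. In all these works the blocks of the substitution are located by a rotation or an odometer.

No such factor exists in a weakly mixing system. Prime number theorems have been obtained for certain specially constructed systems, which are very well approximated by periodic ones [Bo1, Ka]. For horocycle flows, see the partial results of [SU].

We consider two-letter substitutions whose eigenvalues both lie outside the unit circle, such as $1\mapsto1222$, $2\mapsto1$. We assume a coprimality condition, which amounts to weak mixing and cannot be dropped. Our result is an analogue of the theorems of Linnik and Hoheisel: *every factor $w$ has a prime occurrence in $(N-N^{1-c},N]$ as soon as $N\ge(2|w|)^C$*. It comes with an asymptotic formula, uniform in the word and in the point of the subshift.

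The main tool is again the set of return times of long blocks. A return time divisible by a prime $m$ forces a repetition in any sequence correlated with $n\mapsto x_{mn}$. On two letters, different primes force different repetitions. This observation gives exactly the trivial bound for a bilinear sum. The singularity of the spectrum then turns it into a power saving.

Section 2 contains the notation and the main theorem. Section 3 studies the Fourier matrices of the substitution. Sections 4 and 5 estimate linear and bilinear sums, and Section 6 proves the theorem with a sieve. Section 7 lists the cases we do not reach.

## 2. Definitions, notations

### 2.1. Words and substitutions

Let $\zeta$ be a primitive substitution on $\{1,2\}$, and let $\varphi$ be a non-erasing morphism from $\{1,2\}^*$ to the words on any finite alphabet. Let $\Omega$ be the subshift whose factors are the factors of the words $\varphi\zeta^k(1)$. It is minimal and uniquely ergodic, and $\mu(w)$ denotes the frequency of a factor $w$.

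For a word $w$ on $\{1,2\}$, the column vector $[w]\in\mathbb Z^2$ counts its letters. The matrix $S$ of $\zeta$ is defined by $[\zeta(w)]=S[w]$. Its eigenvalues $\lambda>|\theta|$ are real. We introduce the row vectors
$$\ell_k=(|\varphi\zeta^k(1)|,\ |\varphi\zeta^k(2)|)=\ell_0S^k .$$
Throughout the paper we assume:

**(H)** $|\theta|>1$, and the two entries of $\ell_k$ are coprime for every $k$.

We put $\gamma=\log|\theta|/\log\lambda\in(0,1)$. For $1\mapsto1222$, $2\mapsto1$ the eigenvalues are $(1\pm\sqrt{13})/2$, and (H) holds with $\varphi$ the identity.

Suppose that $\varphi$ is the identity and $|\theta|>1$. Then coprimality is equivalent to weak mixing [KSS]. If the entries of some $\ell_k$ have a common divisor $g>1$, recognizability [Mos] shows that all occurrences of a long factor are congruent modulo $g$. The results below are then false.

We write $e(\alpha)=e^{2\pi i\alpha}$ and $\mathbb T=\mathbb R/\mathbb Z$. The distance to $0$ in $\mathbb T$ or $\mathbb T^2$ is $\|\cdot\|$, while $|\cdot|$ is the Euclidean or operator norm. A star on a sum restricts it to reduced fractions. Implied constants depend only on $\zeta$ and $\varphi$. So does the small constant $c>0$, which may change from line to line.

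### 2.2. Blocks

Replacing $\zeta$ by a power changes neither $\Omega$, nor $\gamma$, nor (H). So we may assume that $\zeta$ has a fixed point $X_\zeta$. For each $k$, the sequence $X=\varphi(X_\zeta)$ is the concatenation of the words $\varphi\zeta^k(i)$, where $i$ runs through the letters of $X_\zeta$. We call the corresponding intervals the *$k$-blocks*, and $i$ their *type*. Their lengths are $\asymp\lambda^k$. We use three standard facts.

1. For any $k_0$, an interval of length $Y$ is a union of at most two pieces of $k_0$-blocks and of $O(1)$ $k$-blocks for each $k\ge k_0$ with $\lambda^k\ll Y$.
2. If $w$ is a factor of $X_\zeta$, the coordinates of $[w]$ in an eigenbasis of $S$ are $O(|w|)$ and $O(|w|^\gamma)$. This follows from the same decomposition.
3. Every factor of length $n$ of $X_\zeta$, or of $X$, occurs in every factor of length $Cn$ ([Du, Section 4.2], [DHS]). In particular $\mu(w)\gg1/|w|$.

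### 2.3. Prime occurrences

Let $\pi(I)$ be the number of primes in an interval $I$. Let $\pi(I;x,w)$ be the number of those which are occurrences of $w$ in $x$.

**Theorem 1.** *Assume (H). There is $c>0$ with the following property. Let $x\in\Omega$, let $w$ be a non-empty factor of $x$, and let $I=(N-Y,N]$, where $2\le Y\le N$ are integers and $|w|N/Y\le N^c$. Then*
$$\pi(I;x,w)=\mu(w)\left(\pi(I)+O\left(\frac{Y}{\log N}\exp\left(-\frac{c\log N}{\log(|w|N/Y)+(\log N)^{2/3}}\right)\right)\right).$$

Hoheisel's theorem [IK, Chapter 10] gives $\pi(I)\gg Y/\log N$ in this range. The error term is smaller than this when $N$ is large and $|w|N/Y$ is at most a small enough power of $N$. Hence:

**Corollary 2.** *There are $C,c>0$ such that, for every $x\in\Omega$, every non-empty factor $w$ and every $N\ge(2|w|)^C$, the word $w$ occurs in $x$ at a prime position in $(N-N^{1-c},N]$.*

## 3. The Fourier matrices of the substitution

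Points $\xi\in\mathbb T^2$ are row vectors. Let $C_n(\xi)$ be the $2\times2$ matrix whose $(i,j)$ entry is $\sum e(\xi[u])$, summed over the words $u$ such that $uj$ is a prefix of $\zeta^n(i)$. With $C=C_1$ we have
$$C_n(\xi)=C(\xi S^{n-1})\cdots C(\xi S)\,C(\xi).$$
This is the cocycle studied in [BFGR, BS2].

Proposition 3 and Lemma 5 below hold for every sufficiently high power of $\zeta$. We replace $\zeta$ once and for all by such a power having a fixed point.

### 3.1. The matrices are small at most points

The inequality of the next proposition is the criterion for singular spectrum of [BFGR, BS2]. Its reduction to a Mahler measure on two letters is known, and it has been checked in that way for many examples [So]. We need it for every expanding matrix.

**Proposition 3.** *For all large $n$ we have $\int_{\mathbb T^2}\log|C_n|^2<n\log\lambda$.*

*Proof.* Put $\Delta=\det C$ and $\Delta_n=\det C_n$. Since $\Delta(0)=\det S\neq0$, the integral $\mathfrak m=\int\log|\Delta|$ is finite.

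Let $\omega(\xi)=(1-e(\xi_1),\,1-e(\xi_2))^T$. A telescoping sum gives $C_n(\xi)\omega(\xi)=\omega(\xi S^n)$. The map $\xi\mapsto\xi S$ is ergodic and $\log|\omega|$ is integrable, so one Lyapunov exponent of the cocycle is $0$. The other one is then $\mathfrak m$. Thus $\frac1n\int\log|C_n|\to\max(0,\mathfrak m)$, and we have to prove that $2\mathfrak m<\log\lambda$.

Applying $C_n$ to the vectors $(1,0)^T$ and $\omega$ and taking the determinant, we get
$$\Delta_n(\xi)(1-e(\xi_2))=(C_n)_{11}\,\bigl(1-e(\xi[\zeta^n(2)])\bigr)-(C_n)_{21}\,\bigl(1-e(\xi[\zeta^n(1)])\bigr).$$
The right side is the sum of $e(\xi[u])$ over the prefixes $u1$ of $\zeta^n(12)$, minus the same sum for $\zeta^n(21)$. So it has $O(\lambda^n)$ non-zero coefficients, all equal to $\pm1$.

Call *extreme* the coefficients of a trigonometric polynomial at the vertices of its Newton polygon. Each extreme coefficient of a product is a product of extreme coefficients of the factors, and each extreme coefficient of a factor appears in such a product. Hence the extreme coefficients of $\Delta$, and those of $|\Delta|^2$, are $\pm1$.

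Consider the operator
$$\mathcal Lp(\xi')=\frac1{|\det S|}\sum_{\xi S=\xi'}|\Delta(\xi)|^2p(\xi).$$
The coefficient of $\mathcal Lp$ at $v$ is the coefficient of $|\Delta|^2p$ at $Sv$. Since $S^{-1}$ contracts a suitable norm, the polynomials $p_n=\lambda^{-n}\mathcal L^n\bigl(|1-e(\xi_2)|^2\bigr)$ lie in one finite-dimensional space. They are non-negative, and
$$\int p_n=\lambda^{-n}\int|\Delta_n|^2|1-e(\xi_2)|^2\ll1,$$
so they form a bounded sequence. For a non-zero polynomial $p\ge0$, the concavity of the logarithm gives
$$\int\log\mathcal Lp\ \ge\ 2\mathfrak m+\int\log p. \tag{1}$$

Suppose that $2\mathfrak m\ge\log\lambda$. By (1) we have $\int\log p_n\ge0$, hence $\int p_n\ge1$. A limit point $p$ of the Cesàro means of $(p_n)$ is therefore non-zero, and it satisfies $\mathcal Lp=\lambda p$. For this $p$, inequality (1) must be an equality. So $|\Delta|^2p$ is constant on the fibres of $\xi\mapsto\xi S$, which means that
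$$|\Delta(\xi)|^2p(\xi)=\lambda\,p(\xi S).$$
Let $A$ be the largest modulus of an extreme coefficient of $p$. The extreme coefficients of the left side have modulus at most $A$, while the right side has one of modulus $\lambda A$. This is a contradiction. ∎

**Lemma 4.** *There is $\kappa>0$ such that for every $t\ge1$ there is a trigonometric polynomial $\Psi_t(\xi)=\sum_s\psi(s)e(\xi s)$ with the following properties.*

1. *Its frequencies satisfy $|s|\ll t\lambda^t$, and $\|\Psi_t\|_2\ll e^{-ct}$.*
2. *We have $\Psi_t\ge e^{-\kappa t}$ everywhere, and $|C_t(\xi)|^2\le\lambda^te^{-\kappa t}$ wherever $\Psi_t(\xi)<1$.*

*Proof.* For our power of $\zeta$ we have $\int\log|C|^2<\log\lambda$. Truncate $\log|C|^2$ from below and approximate it uniformly. This gives $\kappa>0$ and a real trigonometric polynomial $P$ of mean zero such that $\log|C|^2\le\log\lambda-2\kappa+P$. Put
$$P_t(\xi)=\sum_{j<t}P(\xi S^j),\qquad \Psi_t=e^{-\kappa t}+\Bigl(\frac{P_t}{\kappa t}\Bigr)^{2\nu},$$
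with an integer $\nu\le t$ to be chosen. Where $\Psi_t<1$ we have $P_t<\kappa t$, which gives property 2. The bound on the frequencies is clear.

For $v\ne0$, the sequence $(S^jv)_j$ splits into finitely many subsequences along which a fixed norm is at least tripled at each step. Such subsequences are dissociate. Rudin's inequality for dissociate sets [Ru] then gives $\|P_t\|_r\le A\sqrt{rt}$ for all $r\ge2$, with $A$ constant. Hence
$$\|\Psi_t\|_2\le e^{-\kappa t}+\bigl(4A^2\nu/\kappa^2t\bigr)^{\nu}.$$
It remains to take $\nu=\lfloor c't\rfloor$ with $c'$ small. ∎

### 3.2. The matrices at rational points

The next two lemmas follow the method of Bufetov and Solomyak [BS1]. The second one is the argument of Erdős and Kahane.

**Lemma 5.** *There is $c_0>0$ such that $|C_n(\xi)|\ll\lambda^n\rho_n(\xi)$, where*
$$\rho_n(\xi)=\exp\Bigl(-c_0\sum_{j<n}\|\xi S^j\|^2\Bigr).$$

*Proof.* The letters of $X_\zeta$ do not alternate, because $(1,-1)S^n$ is unbounded. If both $11$ and $22$ occur, put $w_1=1$ and $w_2=2$. If, say, only $11$ occurs, then $121$ occurs, and we put $w_1=1$ and $w_2=12$. In each case $[w_1],[w_2]$ is a basis of $\mathbb Z^2$, and each $w_h$ followed by its own first letter is a factor. For our power of $\zeta$, these two factors occur in both $\zeta(1)$ and $\zeta(2)$.

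For each $h$, every row of $C(\xi)$ therefore has an entry containing two terms of ratio $e(\xi[w_h])$. It follows that every row has an entry with $|C_{ij}(\xi)|\le C_{ij}(0)-c\|\xi\|^2$. Use the supremum norm weighted by the positive eigenvector of $C(0)$. In this norm, $C(\xi)$ has operator norm at most $\lambda(1-c\|\xi\|^2)$. ∎

**Lemma 6.** *For every $\varepsilon>0$ there is $\kappa'>0$ such that, for all $n$, the set $\{\rho_n\ge e^{-\kappa'n}\}$ is covered by $O(e^{\varepsilon n})$ balls of radius $O(|\theta|^{-n})$.*

*Proof.* Let $\xi_j\in[-\frac12,\frac12)^2$ represent $\xi S^j$. The integer vectors $d_j=\xi_jS-\xi_{j+1}$ are bounded, and $d_j\ne0$ implies $\|\xi S^j\|\gg1$. On the given set, only $O(\kappa'n)$ of $d_0,\dots,d_{n-1}$ are non-zero. For small $\kappa'$ this leaves $O(e^{\varepsilon n})$ possible strings. If $\xi$ and $\xi'$ have the same string, then $(\xi_0-\xi_0')S^n=\xi_n-\xi_n'$ is bounded. ∎

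**Lemma 7.** *There is $c>0$ such that, for all $k$ and $n$,*
$$\sum_{2\le q\le e^{cn}}\frac1{\sqrt q}\ {\sum_{a\bmod q}}^{\!\!*}\ \rho_n\Bigl(\frac aq\ell_k\Bigr)\ll e^{-c\sqrt n}.$$

*Proof.* Consider the range $Q<q\le2Q$, and put $n_1=\lceil2\log(2Q)/\log|\theta|\rceil$. By (H), for every $k'$ the points $\frac aq\ell_{k'}$ are non-zero and $(2Q)^{-2}$-separated in $\mathbb T^2$. By Lemma 6, all but $O(Q^{1/4})$ of them satisfy $\rho_{n_1}<e^{-\kappa'n_1}$.

Apply this with $k'=k,\,k+n_1,\dots,k+(B-1)n_1$, where $B$ is a constant such that $e^{-\kappa'Bn_1}\le Q^{-2}$. The sum of $\rho_{Bn_1}(\frac aq\ell_k)$ over the range is then $O(Q^{1/4})$.

If $c$ is small, at least $n/2$ levels remain. Since $S$ is expanding, a non-zero point of denominator $q$ leaves a fixed neighbourhood of $0$ within $O(\log 2Q)$ steps. So the remaining levels give a factor $O(\exp(-cn/\log2Q))$. The range contributes $O(Q^{-1/4}\exp(-cn/\log2Q))$, and we sum over the powers $Q$ of $2$. ∎

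**Lemma 8.** *Let $v_1,\dots,v_J$ be the vectors $[u]$, where $u$ runs over the prefixes of $\zeta^n(1)$ of lengths $0,\dots,J-1$ and $J=|\zeta^n(1)|$. Every line of $\mathbb R^2$ contains $O(J^{1-c})$ of them.*

*Proof.* We may assume that the line has an equation $\ell v=r$, with $\ell\ne0$ and $r$ integral. The number of points on it is at most
$$\int_0^1\Bigl|\sum_je(\alpha\ell v_j)\Bigr|\,d\alpha\ll\lambda^n\int_0^1\rho_n(\alpha\ell)\,d\alpha .$$
The set of $\alpha$ for which $\alpha\ell$ lies in a given ball of radius $\delta$ has measure $O(\delta)$. We conclude with Lemma 6. ∎

## 4. Sums along arithmetic progressions

Fix a level $k_0$ and a letter $i$, and put $L=\lambda^{k_0}$. Let $T_i$ be the set of first points of the $k_0$-blocks of type $i$. Its density $\delta_i$ is $\asymp1/L$. For an arbitrary integer $n_0\ge0$ we put
$$f(n)=\delta_i^{-1}\,1_{T_i}(n+n_0)-1 .$$
Blocks are now understood to be translated by $-n_0$. All estimates are uniform in $k_0$ and $n_0$.

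The sum of $f$ over consecutive $k_0$-blocks whose types spell a word $u$ is a linear form in $[u]$. This form has coefficients $O(L)$ and vanishes on the Perron direction. By fact 2 of Section 2.2,
$$\sum_{n\in I}f(n)\ll L\,|I|^\gamma \tag{2}$$
for every interval $I$ of positive integers.

For $k\ge k_0$, the restriction of $f$ to a $k$-block depends only on its type. Move the two restrictions so that they start at $0$, and let $G_k(\alpha)\in\mathbb C^2$ be the vector of their transforms $\sum f(n)e(\alpha n)$. Then $G_{k+n}(\alpha)=C_n(\alpha\ell_k)G_k(\alpha)$. Lemma 5 and Parseval's identity give
$$|G_k(\alpha)|\ll\lambda^k\rho_{k-k_0}(\alpha\ell_{k_0}),\qquad\int_{\mathbb T}|G_k|^2\ll L\lambda^k. \tag{3}$$
If $k-t\ge k_0$, Lemma 4 gives $|G_k(\alpha)|^2/\Psi_t(\alpha\ell_{k-t})\le|G_k(\alpha)|^2+\lambda^t|G_{k-t}(\alpha)|^2$. Hence
$$\int_{\mathbb T}\frac{|G_k(\alpha)|^2}{\Psi_t(\alpha\ell_{k-t})}\,d\alpha\ll L\lambda^k. \tag{4}$$
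By (H), a non-zero integer vector $s$ with $\ell_ks=0$ has length $\gg\lambda^k$. So, for large $t$,
$$s\mapsto\ell_ks\ \text{ is injective on the frequencies of }\Psi_t\text{ whenever }k\ge2t. \tag{5}$$

**Lemma 9.** *There is $c_1\in(0,\frac13)$ such that $\int_{\mathbb T}|G_k|\ll L\lambda^{(1/2-c_1)k}$ for all $k\ge k_0$.*

*Proof.* We may assume that $k$ is large. Let $t=\lfloor k/3\rfloor$. If $k-t<k_0$, then $L\ge\lambda^{2k/3}$ and (3) suffices. Otherwise (5) gives $\int\Psi_t(\alpha\ell_{k-t})\,d\alpha=\psi(0)\ll e^{-ct}$, and we combine this with (4) by the Cauchy–Schwarz inequality. ∎

**Proposition 10.** *There is $c_2>0$ such that, if $L\le Y^{c_2}$, then*
$$\sum_{d\le Y^{1/2+c_2}}\ \max_{|I|\le Y}\Bigl|\sum_{n\in I,\ d\mid n}f(n)\Bigr|\ll Ye^{-c\sqrt{\log Y}},$$
*where $I$ runs over intervals of positive integers.*

*Proof.* Put $\Sigma(\alpha)=\max_I|\sum_{n\in I}f(n)e(\alpha n)|$. Detecting $d\mid n$ with additive characters, we see that it is enough to bound
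$$\sum_{q\le Y^{1/2+c_2}}\frac1q\ {\sum_a}^*\ \Sigma(a/q),$$
at the cost of a factor $\log Y$. The term $q=1$ is covered by (2). For the others we use $\Sigma(\alpha)\ll L+\sum_j|G_j(\alpha)|$, where $j\ge k_0$ and $\lambda^j\ll Y$. The terms $L$ are negligible.

Fix a small $\varepsilon>0$, and consider first $2\le q\le Y^\varepsilon$. The levels with $\lambda^j\le Y^{1/2}$ contribute $O(Y^{1/2+\varepsilon})$. By (3) and Lemma 7, the other levels contribute $O(Ye^{-c\sqrt{\log Y}})$.

Now consider $Q<q\le2Q$ with $Q\ge Y^\varepsilon$. Let $k\le j$ be the largest integer with $\lambda^k\le Q^2$. It is at least $k_0$ if $c_2$ is small. The fractions are $(2Q)^{-2}$-separated, and $G_k$ has degree $O(Q^2)$. Gallagher's lemma [Mon, Chapter 1] and Bernstein's inequality give $\sum|G_k(a/q)|\ll Q^2\int|G_k|$. Since $|G_j|\ll\lambda^{j-k}|G_k|$, Lemma 9 yields
$$\frac1Q\sum_{a/q}|G_j(a/q)|\ll LQ\lambda^{j-k}\lambda^{(1/2-c_1)k}\ll L\bigl(\lambda^jQ^{-2c_1}+Q\lambda^{(1/2-c_1)j}\bigr).$$
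For small $c_2$, the sum over $j$ and dyadic $Q$ is $O(Y^{1-c})$. ∎

## 5. Return times and bilinear sums

Put $\eta=(1-\gamma)/4$. For an integer $M\ge2$, put
$$R=\lceil M^{1-2\eta}\rceil\asymp M^{\gamma+2\eta},\qquad H=MR .$$

**Proposition 11.** *There is $c_3>0$ with the following property. Suppose that $L\le M^{c_3}$ and $M^{1/2}\le M'\le M$. Let $\mathcal P\subset(M,2M]$ be a set of primes lying in an interval of length $M'$. Let $|b_n|\le1$ be supported on $H$ consecutive positive integers. Then*
$$\sum_{m\in\mathcal P}\Bigl|\sum_nb_nf(mn)\Bigr|\ll H\bigl(LM^{1-c_3}+M'e^{-c_3\sqrt{\log M}}\bigr).$$

The proof occupies this section. We may assume that $M$ is large. A contribution $O(LHM^{1-c})$ will be called *negligible*.

### 5.1. Preparation

Choose $K$ with $\lambda^K\asymp H$. Choose $t$ with $\lambda^t\asymp M^\varepsilon$, where $\varepsilon$ is a small constant fixed in the course of the proof. We take $c_3$ so small that $k_0\le t$. Write $\Psi=\Psi_t$, and fix $\sigma>0$ such that $\|\Psi\|_2\ll M^{-4\sigma}$. The frequencies of $\Psi$ satisfy $|s|\ll M^{2\varepsilon}$, so there are $O(M^{4\varepsilon})$ of them.

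Cut the support of $b$ into $M$ intervals $U_u$ of $R$ integers each, and put
$$B_u(\beta)=\sum_{n\in U_u}b_ne(-\beta n).$$

For each $m$, the points $mn$ lie in $O(M)$ consecutive $K$-blocks. By linear recurrence, the types of these blocks spell a factor of one fixed word $\zeta^{n'}(1)$ of length $J\asymp M$. Let $v_1,\dots,v_J$ be as in Lemma 8. We can label the blocks by indices $j\le J$ so that block $j$ starts at $\tau_m+\ell_Kv_j$, for some integer $\tau_m$. The differences $\ell_K(v_j-v_{j'})$ are our return times, and they do not depend on $m$.

We treat the two types of blocks separately. Fix one type, and let $g$ be the corresponding entry of $G_K$. Let $\Pi_m$ be the set of pairs $(u,j)$ such that block $j$ has this type and meets $mU_u$. Each $u$, and each $j$, belongs to $O(1)$ pairs of $\Pi_m$. We have to bound
$$\sum_{m\in\mathcal P}\Bigl|\int_{\mathbb T}g(\alpha)e(\alpha\tau_m)Z_m(\alpha)\,d\alpha\Bigr|,\qquad Z_m(\alpha)=\sum_{(u,j)\in\Pi_m}e(\alpha\ell_Kv_j)B_u(m\alpha). \tag{6}$$

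In the expansion of $\int|Z_m|^2$ every term is at most $R$ in modulus, and it vanishes unless $m$ divides $\ell_K(v_j-v_{j'})$. A non-zero integer of size $O(M^3)$ has $O(1)$ prime factors larger than $M$. Hence $\sum_m\int|Z_m|^2\ll R(MJ+J^2)\ll MH$. For arbitrary measurable sets $A_m\subset\mathbb T$ we deduce
$$\sum_m\int_{A_m}|gZ_m|\ll(MH)^{1/2}\Bigl(\sum_m\int_{A_m}|g|^2\Bigr)^{1/2}. \tag{7}$$

Divide $\mathbb T$ into $R$ equal arcs. A *step function* is a non-negative function which is constant on each arc. Let $B_u^*$ be the step function equal on each arc to the supremum of $|B_u|$. The large sieve gives $\|B_u^*\|_2^2\ll R$. So the set of *peaks*
$$\mathcal B=\Bigl\{\beta:\ \sum_uB_u^*(\beta)^2>M^\sigma H\Bigr\}$$
has measure $O(M^{-\sigma})$. We split each integral in (6) according to whether $m\alpha$ lies in $\mathcal B$.

### 5.2. Away from the peaks

Write $\ell=\ell_{K-t}$. By (4) and the Cauchy–Schwarz inequality, the part of (6) with $m\alpha\notin\mathcal B$ is $\ll(LMH\,W)^{1/2}$, where
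$$W=\sum_{m\in\mathcal P}\int_{m\alpha\notin\mathcal B}\Psi(\alpha\ell)\,|Z_m(\alpha)|^2\,d\alpha .$$
The following lemma shows that this part is negligible.

**Lemma 12.** *If $\varepsilon$ is small enough, then $W\ll HM^{1-c}$.*

*Proof.* Put
$$\Gamma(u,u',r)=\int_{\mathbb T\setminus\mathcal B}B_u(\beta)\overline{B_{u'}(\beta)}\,e(r\beta)\,d\beta .$$
We have $|\Gamma|\le R$. Parseval's identity gives
$$\sum_{u,u',r}|\Gamma(u,u',r)|^2=\int_{\mathbb T\setminus\mathcal B}\Bigl(\sum_u|B_u|^2\Bigr)^2\le M^\sigma H^2. \tag{8}$$
Expanding $W$ and using $\ell_K=\ell S^t$, we find
$$W=\sum\psi(s)\,\Gamma(u,u',r).$$
The sum runs over $m\in\mathcal P$, over pairs $(u,j),(u',j')\in\Pi_m$, over frequencies $s$ and over integers $r$, subject to
$$\ell v=mr,\qquad\text{where }v=S^t(v_j-v_{j'})+s .$$

Given $(m,j,j')$ there are $O(1)$ pairs $(u,u')$, and given $(m,u,u')$ there are $O(1)$ pairs $(j,j')$. If $r\ne0$, then $0<|\ell v|\ll M^3$, so each triple $(j,j',s)$ appears in $O(1)$ such terms. Since $|\ell s|\ll tH$, we also have
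$$|j-j'|\ll|r|/R+t. \tag{9}$$
We divide the terms into four classes.

*(a) The terms with $r=0$.* Here $|j-j'|\ll t$, and $s$ is determined by $j$ and $j'$ because of (5). These terms contribute $\ll M\cdot Jt\cdot R\,\|\Psi\|_2\ll tHM^{1-4\sigma}$.

*(b) The terms with $0<|r|\le M^{1+\gamma+\eta}$.* By (9) we have $|j-j'|\ll M^{1-\eta}$. So there are $O(M^{2-\eta+4\varepsilon})$ such terms, each of size $O(R)$.

*(c) The terms with $r\ne0$ and $v\in m\mathbb Z^2$.* The integer vector $v/m$ has length $O(M^{2\varepsilon})$. So $v$ lies on one of $O(M^{4\varepsilon})$ fixed lines through $0$. Once this line, $s$ and $j'$ are given, $v_j$ lies on a line. By Lemma 8 there are $O(M^{2-c+8\varepsilon})$ such terms, with $c$ independent of $\varepsilon$. Each has size $O(R)$.

*(d) The remaining terms.* We claim that in this class $r$ determines $m$. Suppose that $\ell v=mr$ and $\ell\tilde v=\tilde mr$. Both entries of $\det(v,\tilde v)\,\ell$ are integer combinations of $\ell v$ and $\ell\tilde v$. The entries of $\ell$ are coprime, so $r$ divides $\det(v,\tilde v)$.

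On the other hand, the coordinates of $v$ and $\tilde v$ in an eigenbasis of $S$ are $O(M^{1+2\varepsilon})$ and $O(M^{\gamma+2\varepsilon})$. Hence $\det(v,\tilde v)\ll M^{1+\gamma+4\varepsilon}$, which is less than $|r|$ if $4\varepsilon<\eta$. The determinant is therefore zero, and $\tilde mv=m\tilde v$. Since $m$ is prime and does not divide $v$, we get $m=\tilde m$.

Consequently each triple $(u,u',r)$ appears in $O(1)$ terms of class (d). Indeed it determines $m$, then $(j,j')$ up to $O(1)$ choices, and then $s$ by (5). By the Cauchy–Schwarz inequality and (8), the class contributes
$$\ll\bigl(J^2\|\Psi\|_2^2\bigr)^{1/2}\bigl(M^\sigma H^2\bigr)^{1/2}\ll HM^{1-3\sigma}.$$
Since $M^2R=MH$, all four contributions are $O(HM^{1-c})$ when $\varepsilon$ is small. ∎

It remains to bound $\sum_m\int_{m\alpha\in\mathcal B}|gZ_m|$.

### 5.3. Near the fractions of small denominator

Put $Q_0=\lambda^{4t}$. Let $\mathfrak M$ be the union of the arcs $\mathfrak M_{a/q}=\{|\alpha-a/q|\le1/(qM)\}$ over the reduced fractions with $q\le Q_0$.

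**Lemma 13.** *If $\varepsilon$ is small enough, then*
$$\sum_m\int_{\mathfrak M}|gZ_m|\ll LHM^{\gamma}+HM'e^{-c\sqrt{\log M}}.$$

*Proof.* Choose $k$ with $\lambda^k\asymp M$. Each entry of $C_{K-k}(\alpha\ell_k)$ is a sum of $O(R)$ exponentials whose frequencies are $\gg M$ apart. By the mean value theorem for such sums [Mon], the integral of its squared modulus over an interval of length $2/M$ is $O(R/M)$. Hence
$$\int_{\mathfrak M_{a/q}}|g|^2\ll\frac RM\,\sup_{\mathfrak M_{a/q}}|G_k|^2 .$$

For $q=1$, partial summation and (2) give $|G_k|\ll LM^\gamma$ on the arc. By (7) this arc contributes $O(LHM^\gamma)$.

Let $q\ge2$, and put $\rho=\rho_{k-k_0}(\frac aq\ell_{k_0})$. On the arc we have $\sum_{j<k}|(\alpha-a/q)\ell_j|\ll1$, so $\rho_{k-k_0}(\alpha\ell_{k_0})\ll\rho$. Then (3) gives $\int_{\mathfrak M_{a/q}}|g|^2\ll H\rho^2$.

When $\alpha$ runs over the arc, $m\alpha$ stays within $2/q$ of $ma/q$. As $m$ runs over $q$ consecutive integers, these intervals cover $\mathbb T$ a bounded number of times. Since $q\le Q_0\le M'$, we obtain for each $u$
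$$\sum_{m\in\mathcal P}\int_{\mathfrak M_{a/q}}|B_u(m\alpha)|^2\,d\alpha\ll\frac{M'R}{qM}.$$
We have $|Z_m(\alpha)|\ll\sum_u|B_u(m\alpha)|$. By the Cauchy–Schwarz inequality, the arc contributes
$$\ll M\,(M'H\rho^2)^{1/2}\Bigl(\frac{M'R}{qM}\Bigr)^{1/2}=HM'\frac{\rho}{\sqrt q}.$$
For small $\varepsilon$, Lemma 7 applies with $n=k-k_0\gg\log M$ and gives the result. ∎

### 5.4. The remaining peaks

We first remove the set where $\Psi(\alpha\ell_{2t})<1$. On this set Lemma 4 gives
$$|g(\alpha)|^2\le\lambda^te^{-\kappa t}\,|C_{K-3t}(\alpha\ell_{3t})|^2\,|G_{2t}(\alpha)|^2 .$$
The gaps between the frequencies of an entry of $C_{K-3t}(\alpha\ell_{3t})$ exceed the degree of $G_{2t}$. By Parseval's identity, the integral of the right side is $O(LHe^{-\kappa t})$. By (7) this set is negligible. We are left with
$$\mathcal G=\{\alpha\notin\mathfrak M:\ \Psi(\alpha\ell_{2t})\ge1\}.$$

For a step function $F$, put
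$$F^\sharp(\alpha)=\sum_{1\le r\le R,\ \|r\alpha\|\le1/M}|\widehat F(r)| .$$

**Lemma 14.** *Every step function $F$ satisfies*
$$\sum_{M<m\le2M}F(m\alpha)\ll M\bigl(\|F\|_1+F^\sharp(\alpha)\bigr),\qquad\int_{\mathcal G}(F^\sharp)^2\ll M^{-1-3\sigma}\|F\|_2^2 .$$

*Proof.* Up to a constant factor, $F$ is at most its convolution with the Fejér kernel of order $R$. Evaluate this convolution at $m\alpha$, multiply by $\bigl(\frac{\sin(\pi m/4M)}{\pi m/4M}\bigr)^2$, and sum over all $m\in\mathbb Z$. The Fourier series of this weight is $4M\max(0,1-4M\|\beta\|)$. The first inequality follows.

Let $\alpha\in\mathcal G$. Since $2R<M$, there is at most one reduced fraction $a/q$ with $q\le R$ and $|\alpha-a/q|\le1/(qM)$. Its denominator exceeds $Q_0$. Every $r$ counted in $F^\sharp(\alpha)$ has the form $r=qh$ with $\|q\alpha\|\le1/(hM)$. The Cauchy–Schwarz inequality gives
$$F^\sharp(\alpha)^2\ll\log M\sum_{q>Q_0}\ \sum_{h\le R/q}h\,|\widehat F(qh)|^2\,\Psi(\alpha\ell_{2t})\,1_{\|q\alpha\|\le1/(hM)} .$$
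The last indicator has period $1/q$. By (5), the non-zero frequencies $s$ of $\Psi$ satisfy $0<|\ell_{2t}s|<Q_0$. Therefore
$$\int_{\mathbb T}\Psi(\alpha\ell_{2t})\,1_{\|q\alpha\|\le1/(hM)}\,d\alpha=\frac{2\psi(0)}{hM}.$$
We conclude with $\psi(0)\ll M^{-4\sigma}$ and the divisor bound. ∎

Apply the lemma to $F=1_{\mathcal B}$. The set $\mathcal E=\{\alpha\in\mathcal G:F^\sharp(\alpha)>M^{-\sigma}\}$ has measure $O(M^{-1-2\sigma})$.

For $\alpha\in\mathcal G\setminus\mathcal E$, only $O(M^{1-\sigma})$ values of $m$ satisfy $m\alpha\in\mathcal B$. By (3) and (7), this part is negligible.

On $\mathcal E$ we apply the lemma to the functions $B_u^*$:
$$\begin{aligned}\sum_m\int_{\mathcal E}|gZ_m|&\ll\sum_uM\,\|g\|_2\Bigl(|\mathcal E|^{1/2}\|B_u^*\|_1+\|(B_u^*)^\sharp\|_{L^2(\mathcal G)}\Bigr)\\&\ll M^2(LH)^{1/2}M^{-1/2-\sigma}R^{1/2}=L^{1/2}HM^{1-\sigma}.\end{aligned}$$
This is negligible too, and Proposition 11 is proved. ∎

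## 6. From bilinear sums to primes

Let $w$, $N$, $Y$ and $I$ be as in Theorem 1, with $N$ large. Choose $k_0$ such that $L\asymp|w|^2\exp((\log N)^{2/3})$, and put
$$U=LN/Y,\qquad E=\frac Y{\log N}\exp\Bigl(-\frac{c\log N}{\log U}\Bigr).$$
Thus $E$ is the error term of the theorem, up to the value of $c$. By taking the constant of the theorem small, we may assume that $U$ is less than any prescribed power of $N$. Note that $\log U\gg(\log N)^{2/3}$. So any term $O(Y\exp(-c(\log N)^{1/3}))$ is $O(E)$, after decreasing $c$ in $E$.

### 6.1. The case of the first points of the blocks

The decomposition in the next proof is adapted from Duke, Friedlander and Iwaniec [DFI]. It has no remainder range here, because Proposition 10 goes beyond the exponent $1/2$. This matters since $f$ is not bounded uniformly in $L$.

**Proposition 15.** *We have $\sum_{p\in I}f(p)\ll E$.*

*Proof.* Put $z=N^{1/3}$, $D=N^{c_2/2}$ and $y=U^A$, where $A$ is a large constant. We may assume that $c_2$ is small and that $y<D<z$. Let $P^-(n)$ be the least prime factor of $n$, with $P^-(1)=\infty$. Let $d$ run over $1$ and the primes in $(z,\sqrt N]$. Put
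$$I_d=\{n\ge d:\ dn\in I\},\qquad\Phi(d,y)=\sum_{n\in I_d,\ P^-(n)>y}f(dn).$$
An integer of $(1,N]$ with no prime factor $\le z$ is a prime or a product of two primes. Hence
$$\sum_{p\in I}f(p)=\Phi(1,z)-\sum_{d>1}\Phi(d,z)+O(Lz).$$
Buchstab's identity gives
$$\Phi(d,z)=\Phi(d,y)-\sum_{\substack{y<m\le z\\ m\text{ prime}}}\ \sum_{\substack{mn\in I_d\\ P^-(n)\ge m}}f(dmn). \tag{10}$$

*The terms $\Phi(d,y)$.* We use the fundamental lemma of the sieve [IK, Lemma 6.3]. It provides weights $|\omega_h^\pm|\le1$, supported on the integers $h\le D$ dividing $\prod_{p\le y}p$, such that
$$\sum_{h\mid n}\omega_h^-\le1_{P^-(n)>y}\le\sum_{h\mid n}\omega_h^+,\qquad\sum_h\frac{\omega_h^+-\omega_h^-}h\ll\frac{e^{-\log D/\log y}}{\log y}.$$
Since $f+1\ge0$, we deduce
$$|\Phi(d,y)|\ll\frac Yd\cdot\frac{e^{-\log D/\log y}}{\log y}+D+\sum_h\Bigl|\sum_{n\in I_d,\ h\mid n}f(dn)\Bigr|,$$
where $h$ runs over the same integers. The products $dh$ are distinct, and they are at most $\sqrt ND\le Y^{1/2+c_2}$. Moreover $\sum_d1/d\ll1$. By Proposition 10, $\sum_d|\Phi(d,y)|\ll E$.

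*The double sums in (10).* Cover $(y,z]$ by $O(\log N)$ disjoint intervals $(M,2M]$ with $y/2\le M\le z$. Cut each of them into $O(N/Y)$ pieces of length at most $M'=MY/N$. If $A$ is large, then $M'\ge M^{1/2}$ and $L\le M^{c_3}$.

Fix a piece. For given $d$ and $n$, the conditions in (10) restrict the prime $m$ to a subinterval of the piece. The indicator of this subinterval can be written on $[1,N]$ as
$$\sum_{|h|\le N}c_h(d,n)\,e\Bigl(\frac{hm}{2N+1}\Bigr),\qquad c_h(d,n)\ll\frac1{1+|h|}.$$
The subinterval is empty unless $r=dn$ lies in a fixed interval of length $O(Y/M)$. Each $r\le N$ has at most three representations $dn$. So, at the cost of a factor $\log N$, the piece contributes a sum $\sum_m|\sum_rb_rf(mr)|$, with $|b_r|\le1$ supported on that interval.

We have $MH\ll N^{1-2\eta/3}\le Y$. So the interval is covered by $O(Y/(MH))$ intervals of $H$ integers, and Proposition 11 applies to each of them. The range $(M,2M]$ contributes
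$$\ll\log N\cdot\frac NY\cdot\frac YM\Bigl(LM^{1-c_3}+M'e^{-c_3\sqrt{\log M}}\Bigr)=Y\log N\Bigl(UM^{-c_3}+e^{-c_3\sqrt{\log M}}\Bigr).$$
Since $M\ge U^A/2$, the total over all ranges is $O(Y\exp(-c(\log N)^{1/3}))$. ∎

### 6.2. The case of an arbitrary factor

By minimality there is $n_0$, as large as we wish, such that $x_n=X_{n+n_0}$ for $1\le n\le N+|w|$. The positions of $X$ are partitioned into the sets $T_i+h$, where $i\in\{1,2\}$ and $0\le h<|\varphi\zeta^{k_0}(i)|$. Apply Proposition 15 with $n_0-h$ in place of $n_0$. It shows that the number of primes $p\in I$ with $p+n_0\in T_i+h$ is
$$\delta_i\bigl(\pi(I)+O(E)\bigr).$$

If $h+|w|\le|\varphi\zeta^{k_0}(i)|$, then either every point of $T_i+h$ is an occurrence of $w$, or none is. The remaining sets number at most $2|w|$. Since $\mu(w)\gg1/|w|$, their total density is
$$O(|w|/L)=O\bigl(\mu(w)\exp(-(\log N)^{2/3})\bigr).$$
Summing over $i$ and $h$, we obtain $\pi(I;x,w)=\mu(w)(\pi(I)+O(E))$. This proves Theorem 1. ∎

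## 7. Open problems and perspectives

### 7.1. Larger alphabets

Theorem 1 covers morphic images on any alphabet, but the substitution itself must have two letters. The essential use of this restriction is in class (d) of Lemma 12. There, two return vectors with the same quotient $r$ must be parallel, because their determinant is divisible by $r$ and smaller than $r$. With more letters, the return vectors may fill a box containing more points than there are values of $r$. Our argument then gives nothing. We expect Corollary 2 to hold for every weakly mixing primitive substitution.

### 7.2. Other eigenvalues

We do not treat the case $|\theta|\le1$, nor lengths with a common divisor. When $|\theta|=1$, a rational point of $\mathbb T^2$ can stay close to $0$ forever, and the proof of Lemma 7 breaks down.

### 7.3. The exponent

The constant $C$ of Corollary 2 depends on the gap in Proposition 3, and we have not computed it for any example. Linear recurrence and the usual random model of the primes suggest that every factor of length $n$ has a prime occurrence below $n^{1+o(1)}$.
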